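# The Banach–Mazur Distance Between a Normed Space and Its Dual

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study how far an $n$-dimensional real normed space can be from its dual in the Banach–Mazur distance. The pair $\ell_1^n,\ell_\infty^n$ has distance of order $\sqrt n$, and Bourgain and Milman proved in 1986 that the distance never exceeds $n^{5/6}$ up to logarithmic factors. We show that the correct exponent is $1/2$: the largest distance lies between $c\sqrt{n\log n}$ and $C\sqrt n(\log n)^2$. In particular, it is not $O(\sqrt n)$. The upper bound follows from a dimension-free inequality: a space at distance $d$ from Euclidean space is at distance $O(d\log^2(2d))$ from its dual. The isomorphism is a weighted direct sum of orthogonal maps. In its blocks, low-dimensional parts of the space are superimposed on high-dimensional ones, which resembles a coding scheme of Frey, Bjelaković, Gastpar and Zhu. The lower bound uses an $\ell_1$-sum of random spaces built from dual BCH codes.

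## I. Introduction

Two $n$-dimensional normed spaces are at Banach–Mazur distance at most $n$ [1], and this order is attained by independent random spaces [2]. A space and its dual are always much closer. Bourgain and Milman [3] bounded their distance by $n^{5/6}$ times a power of $\log n$, while the cube and the cross-polytope show that the order $\sqrt n$ occurs. In geometric terms, the problem is to determine how well a symmetric convex body can approximate its own polar after a linear change of coordinates.

The natural candidate for an isomorphism is a random orthogonal matrix. Its norm is governed by a peak quantity and a Gaussian average, and these are optimized by two different ellipsoids. One can split the space into parts on which the ellipsoids are nearly proportional, but parts of small dimension then give poor estimates. A similar conflict between peak and average constraints arises in communication when a signal of low rate is given its own time slots. Frey, Bjelaković, Gastpar and Zhu [4] resolve it by letting this signal share long blocks with a signal of high rate. In this work, we combine a similar sharing of blocks with a fixed point argument and determine the distance to the dual up to logarithmic factors.

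### A. Prior Work

*a) Extremal distances.* For background, we refer to the monograph [5] and the recent survey [6]. The largest distance to the cube was long known to be $O(n^{5/6})$ [7]. Friedland, Naor and Youssef [8] recently improved this to $O(n^{2/3})$, and lower bounds are given in [9], [10]. For the distance to the dual, we know of no upper bound with a smaller exponent than that of [3], and of no earlier lower bound of larger order than $\sqrt n$. Our lower bound uses Gluskin's method [2] of choosing random vertices and taking a union bound over a net of operators.

*b) Random orthogonal factorizations.* This method, on which [3] also rests, goes back to [11]–[13]. It combines Chevet's inequality [14] with the comparison of orthogonal and Gaussian matrices due to Marcus and Pisier [15]. Our Lemma 2 is a routine block version of this combination. The Gaussian averages are usually controlled by the $\ell$-position of Lewis [16] and of Figiel and Tomczak-Jaegermann [17], together with Pisier's bound on the $K$-convexity constant [18]. We use a weighted form of the $\ell$-position in which the weights depend on the position itself. Fixed point theorems have been used to choose ellipsoids before, for instance in [18, Chapter 7].

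*c) Sharing a block under peak and average constraints.* In [4], an analog value is repeated over a block of channel uses. A digital codeword is placed in the orthogonal complement by a block-diagonal isometry, which the receiver undoes by transposition. A signal that fills a fraction $\rho$ of the dimensions can then have $1/\rho$ times the power per dimension without violating the peak constraint. A related absorption device for orthonormal systems is due to Olevskii [19]; see also [20].

Our construction resembles that of [4] in the block-diagonal form of the map and this exchange rate between dimension and power. We do not use the explicit matrices of [4], which are adapted to the maximum norm. Moreover, the block lengths are design parameters in [4], whereas here they have to be extracted from the norm.

### B. Contribution and Outline

We prove the following results.

- The distance from a space to its dual is almost linear in its distance to Euclidean space, independently of the dimension. This lowers the exponent $5/6$ of [3] to the optimal value $1/2$.
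- There are spaces at distance $c\sqrt{n\log n}$ from their duals. Hence the cube is not extremal even up to a constant, and a logarithmic factor in the upper bound is necessary.
- As the main tool, we show that a normed space with a given inner product splits into orthogonal blocks, each of which satisfies an $\ell$-position estimate in terms of its own dimension.

Section II fixes notation and lists the known facts that we use. Section III states the main result. Section IV constructs the isomorphism, and Section V proves the lower bound. Section VI describes what remains open. The Appendix contains a table of symbols and the proofs of two technical lemmas.

## II. Problem Setting

### A. Spaces and Distances

All spaces are real and finite-dimensional. We write $\langle\cdot,\cdot\rangle$ and $|\cdot|$ for the standard inner product and norm on $\mathbb R^n$, and $[L]:=\{1,\dots,L\}$. The dual of $X=(\mathbb R^n,\|\cdot\|_X)$ is identified with $\mathbb R^n$ under the norm $\|y\|_{X^*}:=\max\{\langle x,y\rangle:\|x\|_X\le1\}$. Thus

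$$\|T\|_{X\to Y^*}=\max\{\langle Tx,y\rangle:\|x\|_X\le1,\ \|y\|_Y\le1\}=\|T^{\mathsf T}\|_{Y\to X^*}.\tag{1}$$

We denote the largest singular value of a matrix by $\|\cdot\|_{\rm op}$, the sum of its singular values by $\|\cdot\|_{S_1}$, and its Hilbert–Schmidt norm by $\|\cdot\|_{\rm HS}$. The letters $c,C$ stand for positive absolute constants.

The Banach–Mazur distance is $d_{\rm BM}(X,Y):=\min\|T\|_{X\to Y}\|T^{-1}\|_{Y\to X}$, where $T$ ranges over invertible matrices. We put

$$d_X:=d_{\rm BM}(X,\ell_2^n),\qquad \Delta_n:=\sup\{d_{\rm BM}(X,X^*):\dim X=n\}.$$

### B. Gaussian Averages

Throughout, $g$ denotes a standard Gaussian vector of the appropriate dimension.

**Definition 1.** For a linear map $A:\mathbb R^k\to X$, let $\ell_X(A):=(\mathbb E\|Ag\|_X^2)^{1/2}$. The $K$-convexity constant $\kappa(X)$ is the least number such that

$$\ell_X\big(\mathbb E[F(g)g^{\mathsf T}]\big)\le\kappa(X)\big(\mathbb E\|F(g)\|_X^2\big)^{1/2}$$

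for all $k$ and all measurable $F:\mathbb R^k\to X$ with $\mathbb E\|F(g)\|_X^2<\infty$.

**Lemma 1.** *Let $X$ be an $n$-dimensional normed space.*

1. *$\ell_X(AD)\le\|D\|_{\rm op}\,\ell_X(A)$ for all $n\times n$ matrices $A,D$.*
2. *$d_X\le\sqrt n$.*
3. *$\kappa(X^*)=\kappa(X)\le C\log(2d_X)$.*

*Proof.* Item 1 holds because $\ell_X$ is a norm, $g$ is rotation invariant, and every contraction is a convex combination of orthogonal matrices. Item 2 is John's theorem [1]. In item 3, the equality holds because the projection onto linear functions of $g$ is self-adjoint, and the inequality is Pisier's theorem [18, Theorem 2.5]. ∎

### C. Block Structures

**Definition 2.** A *block structure* on $\mathbb R^n$ consists of an orthogonal decomposition $\mathbb R^n=\bigoplus_jE_j$ into nonzero subspaces and a *level* $t_j>0$ for each of them. We write $n_j:=\dim E_j$, let $P_j$ be the orthogonal projection onto $E_j$, and put

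$$D_-:=\sum_j\frac{1}{\sqrt{n_jt_j}}\,P_j,\qquad D_+:=\sum_j\sqrt{\frac{t_j}{n_j}}\,P_j.$$

## III. Main Result

**Theorem 1.** *For every $n\ge2$,*

$$c\sqrt{n\log n}\ \le\ \Delta_n\ \le\ C\sqrt n\,(\log n)^2.\tag{2}$$

*Moreover, every finite-dimensional real normed space satisfies*

$$d_{\rm BM}(X,X^*)\ \le\ 4050\,\kappa(X)\,d_X\log_2(2d_X)\ \le\ C\,d_X\log^2(2d_X).\tag{3}$$

*Proof.* The first inequality in (3) follows from Lemmas 2 and 4, as shown at the end of Section IV. The second inequality in (3) and the upper bound in (2) then follow from Lemma 1. The lower bound in (2) is Corollary 1 in Section V. ∎

For comparison, passing through $\ell_2^n$ gives only $d_{\rm BM}(X,X^*)\le d_X^2$. By (2) and John's theorem, the factor $\log^2(2d_X)$ in (3) cannot be replaced by one of smaller order than $\sqrt{\log(2d_X)}$.

**Remark 1** *(Comparison with time sharing).* The classical $\ell$-position provides a positive definite $B$ with $\ell_X(B)\ell_{X^*}(B^{-1})\le\kappa(X)n$. Suppose that each dyadic part of the spectrum of $B$ is given a block of its own, in analogy with the time sharing discussed in [4, Remarks 1 and 2]. For a block $E_j$, this yields $\ell_X(P_j)\ell_{X^*}(P_j)\le2\kappa(X)n$, however small $n_j$ is. Lemma 2 then loses a factor $n/n_j$.

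To avoid this loss, each direction should carry a weight of order $1/n_j$ instead of $1/n$. But $n_j$ depends on the position that we are trying to choose, and it can jump by a large factor when eigenvalues cross a dyadic boundary. Letting small parts share the blocks of large ones allows us to replace these dimensions by a slowly varying envelope. The envelope can be made continuous at a constant cost, and Brouwer's theorem then applies.

## IV. Achievability

In this section, we prove (3). Subsection A estimates a random block-diagonal orthogonal map. Subsection B constructs blocks for a given quadratic form. Subsection C finds a quadratic form whose blocks suit the norm.

### A. Block-Diagonal Orthogonal Maps

**Lemma 2.** *Let $Y=(\mathbb R^n,\|\cdot\|_Y)$ satisfy $\|y\|_Y\le a|y|$ for all $y$. Let $\mathbb R^n=\bigoplus_jE_j$ be an orthogonal decomposition, with $n_j,P_j$ as in Definition 2. Let $c_j>0$, and let $U_j$ be independent Haar distributed orthogonal maps of $E_j$. Then*

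$$\mathbb E\Big\|\bigoplus_jc_jU_j\Big\|_{Y^*\to Y}\le5a\;\ell_Y\Big(\sum_j\frac{c_j}{\sqrt{n_j}}P_j\Big).$$

The proof is given in Appendix B.

### B. Construction of Shared Blocks

Fix $\Lambda\ge1$ and put

$$J:=\lfloor\log_2\Lambda\rfloor+1,\qquad\mathcal M:=\{M\in\mathbb R^{n\times n}:M=M^{\mathsf T},\ I\preceq M\preceq\Lambda I\}.$$

**Lemma 3.** *There is a continuous map $M\mapsto B_M$ from $\mathcal M$ to the symmetric positive definite matrices such that every $M\in\mathcal M$ has the following properties.*

1. *(Total power.) $\operatorname{tr}(B_MMB_M)\le2J$.*
2. *(Domination.) There is a block structure with*
$$\|B_M^{-1}D_-\|_{\rm op}\le\sqrt{20},\qquad\|(MB_M)^{-1}D_+\|_{\rm op}\le\sqrt{20}.$$

The block structure is not required to depend continuously on $M$.

*Proof.* The indices $k,l$ range over $\{0,\dots,J-1\}$. Let $\rho(s,t):=\min(s/t,t/s)$. For each $k$, fix a continuous function $\psi_k:(0,\infty)\to[0,1]$ that equals $1$ on $[2^k,2^{k+1}]$ and vanishes outside $(2^{k-1},2^{k+2})$. For $t\in[1,\Lambda]$, define

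$$\mu_M(t):=\max_l\ \rho(t,2^l)\operatorname{tr}\psi_l(M),\qquad B_M:=\big(M\,\mu_M(M)\big)^{-1/2}.$$

The function $(M,t)\mapsto\mu_M(t)$ is continuous and strictly positive on the compact set $\mathcal M\times[1,\Lambda]$. Hence $f_M(t):=(t\mu_M(t))^{-1/2}$ depends continuously on $M$ in the supremum norm. Since

$$\|B_M-B_{M'}\|_{\rm op}\le\|f_M(M)-f_M(M')\|_{\rm op}+\|f_M-f_{M'}\|_\infty,$$

the map $M\mapsto B_M$ is continuous.

Now fix $M$, with orthonormal eigenvectors $v_1,\dots,v_n$ and eigenvalues $\lambda_1,\dots,\lambda_n$. Write $\mu_i:=\mu_M(\lambda_i)$. We define cells, their sizes, and the envelope of the sizes by

$$\mathcal C_k:=\{i:2^k\le\lambda_i<2^{k+1}\},\qquad m_k:=|\mathcal C_k|,\qquad e_k:=\max_l\ m_l\,2^{-|k-l|}>0.$$

The cells partition $[n]$. For $i\in\mathcal C_k$ and every $l$,

$$\tfrac12\,2^{-|k-l|}\le\rho(\lambda_i,2^l)\le2\cdot2^{-|k-l|}.\tag{4}$$

With the convention $m_{-1}=m_J=0$, we also have

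$$m_l\le\operatorname{tr}\psi_l(M)\le m_{l-1}+m_l+m_{l+1}\le5e_k2^{|k-l|}.$$

Together with (4), this gives

$$\tfrac12m_k\le\mu_i\le10e_k\qquad(i\in\mathcal C_k).\tag{5}$$

For item 1, note that $\operatorname{tr}(B_MMB_M)=\sum_i1/\mu_i$. By (5), each cell contributes at most $2$ to this sum.

For item 2, we assign to each $k$ a *host* $h(k)$. Among the indices $l$ with $m_l2^{-|k-l|}=e_k$, let $h(k)$ be one for which $m_l$ is largest. Then $m_k/m_{h(k)}\le2^{-|k-h(k)|}$. In words, a cell joins another cell only if its share of the dimensions is at most the ratio of the smaller level to the larger. This resembles the exchange rate of [4].

Every host is its own host. Indeed, let $l=h(k)$, and suppose that some $l'\ne l$ satisfies $m_{l'}2^{-|l-l'|}\ge m_l$. Then $m_{l'}>m_l$, and the triangle inequality gives

$$m_{l'}2^{-|k-l'|}\ge m_l2^{-|k-l|}=e_k.$$

This contradicts the choice of $h(k)$. Hence $h(l)=l$.

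For each host $l$, let $E_l$ be spanned by the vectors $v_i$ with $i\in\bigcup_{h(k)=l}\mathcal C_k$, and let $t_l:=2^l$. Since $h(l)=l$, we have $n_l\ge m_l>0$, so this is a block structure. If $i\in\mathcal C_k$ and $h(k)=l$, then (5) and (4) give

$$\mu_i\le10\,m_l2^{-|k-l|}\le20\,n_l\,\rho(\lambda_i,t_l).\tag{6}$$

The two matrices in item 2 are diagonal in the basis $(v_i)$. The squares of their $i$-th diagonal entries are

$$\frac{\mu_i}{n_l}\cdot\frac{\lambda_i}{t_l}\qquad\text{and}\qquad\frac{\mu_i}{n_l}\cdot\frac{t_l}{\lambda_i}.$$

By (6), both are at most $20$. ∎

### C. Blocks Adapted to the Norm

**Lemma 4.** *Suppose that*

$$|x|\le\|x\|_X\le d|x|\qquad(x\in\mathbb R^n).\tag{7}$$

*Let $\Lambda:=d^2+1$ and $J:=\lfloor\log_2\Lambda\rfloor+1$. Then there is a block structure with*

$$\ell_X(D_-)\le9\sqrt J,\qquad\ell_{X^*}(D_+)\le9\,\kappa(X)\sqrt J.$$

*Proof.* We first regularize the norm. Define a norm $p$ and a function $\Phi$ by

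$$p(x)^2:=|x|^2+\min_{y\in\mathbb R^n}\big(\|y\|_X^2+d^2|x-y|^2\big),\qquad\Phi:=\tfrac12p^2.$$

The choice $y=x$ and the inequality $\|x\|_X\le\|y\|_X+d|x-y|$ show that

$$\tfrac12\|x\|_X^2\le p(x)^2\le2\|x\|_X^2.\tag{8}$$

The function $p(x)^2-|x|^2$ is convex, and so is

$$\Lambda|x|^2-p(x)^2=\max_y\big(2d^2\langle x,y\rangle-d^2|y|^2-\|y\|_X^2\big).$$

A convex function $\Phi$ for which $\frac\Lambda2|\cdot|^2-\Phi$ is convex is differentiable with a $\Lambda$-Lipschitz gradient [21, Theorem 18.15]. Hence the Hessian $\nabla^2\Phi$ exists almost everywhere and coincides with the distributional Hessian. By the two convexity properties, it belongs to $\mathcal M$ almost everywhere.

Since $p$ is a norm, we have $\langle\nabla\Phi(x),y\rangle\le p(x)p(y)$, with equality for $y=x$. With (8), we obtain

$$\langle\nabla\Phi(x),x\rangle=p(x)^2,\qquad\|\nabla\Phi(x)\|_{X^*}\le\sqrt2\,p(x).\tag{9}$$

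For a positive definite matrix $B$, put $H(B):=\mathbb E\,\nabla^2\Phi(Bg)$. The vector $Bg$ has a density, so $H(B)\in\mathcal M$. Gaussian integration by parts for the Lipschitz map $\nabla\Phi$ gives

$$\mathbb E\big[\nabla\Phi(Bg)\,g^{\mathsf T}\big]=H(B)\,B.\tag{10}$$

The left side is continuous in $B$ by dominated convergence, so $H$ is continuous. Therefore $M\mapsto H(B_M)$, with $B_M$ from Lemma 3, is a continuous map of the compact convex set $\mathcal M$ into itself. By Brouwer's theorem, it has a fixed point $M$. Write $B:=B_M$, so that $H(B)=M$.

By (9), (10) and item 1 of Lemma 3,

$$\mathbb E\,p(Bg)^2=\mathbb E\langle\nabla\Phi(Bg),Bg\rangle=\operatorname{tr}(BMB)\le2J.$$

Hence $\ell_X(B)\le2\sqrt J$ by (8). Next, we apply Definition 1 in the space $X^*$ to $F(g):=\nabla\Phi(Bg)$. By (10) and (9),

$$\ell_{X^*}(MB)\le\kappa(X^*)\big(2\,\mathbb E\,p(Bg)^2\big)^{1/2}\le2\,\kappa(X)\sqrt J.$$

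Finally, take the block structure from item 2 of Lemma 3. Item 1 of Lemma 1 gives

$$\ell_X(D_-)\le\sqrt{20}\,\ell_X(B),\qquad\ell_{X^*}(D_+)\le\sqrt{20}\,\ell_{X^*}(MB).$$

Since $2\sqrt{20}<9$, the lemma follows. ∎

**Remark 2** *(Individual blocks).* Multiplying $D_-$ and $D_+$ on the right by $P_j$ shows that every block satisfies

$$\ell_X(P_j)\,\ell_{X^*}(P_j)\le81\,\kappa(X)\,J\,n_j.$$

In contrast with Remark 1, the right side is proportional to the dimension of the block.

*Proof of the first inequality in (3).* A linear change of coordinates replaces $X$ and $X^*$ by isometric copies, so we may assume (7) with $d=d_X$. Then $\|y\|_{X^*}\le|y|$ for all $y$. Take the block structure from Lemma 4 and independent Haar distributed orthogonal maps $U_j$ of the blocks. Define

$$T:=\bigoplus_jt_j^{1/2}\,U_j,\qquad\text{so that}\qquad T^{-1}=\bigoplus_jt_j^{-1/2}\,U_j^{\mathsf T}.$$

The maps $U_j^{\mathsf T}$ are also independent and Haar distributed. We apply Lemma 2 once with $Y=X^*$ and $a=1$, and once with $Y=X$ and $a=d$. This gives

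$$\mathbb E\|T\|_{X\to X^*}\le5\,\ell_{X^*}(D_+)\le45\,\kappa(X)\sqrt J,$$

$$\mathbb E\|T^{-1}\|_{X^*\to X}\le5d\,\ell_X(D_-)\le45\,d\sqrt J.$$

By the Cauchy–Schwarz inequality, the square root of the product of these two norms has expectation at most $45\sqrt{\kappa(X)dJ}$. So for some realization, the product is at most $2025\,\kappa(X)\,dJ$. It remains to note that $J\le\log_2(2d^2)+1=2\log_2(2d)$. ∎

## V. Converse

In this section, we prove the lower bound in (2). We build about $\log m$ spaces of dimension $m$. Each is at distance at least $c\sqrt m$ from its own dual, and the corresponding bound for the duals of the others grows geometrically. This forces an isomorphism from their $\ell_1$-sum to its dual to be nearly block-diagonal. A block-diagonal isomorphism from an $\ell_1$-sum to an $\ell_\infty$-sum loses a factor equal to the number of summands.

The spaces are made from two families of vectors, whose existence is proved in Appendix C.

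**Lemma 5.** *Let $m$ be a sufficiently large power of two, and let $N:=m^4$. There are unit vectors $x_1,\dots,x_N,u_1,\dots,u_N\in\mathbb R^m$ with the following properties.*

1. *(Small correlations.) $|\langle x_i,u_l\rangle|\le30/\sqrt m$ for all $i,l$.*
2. *(Covariance.) $\frac1N\sum_ix_ix_i^{\mathsf T}\succeq\frac1{2m}I$ and $\frac1N\sum_lu_lu_l^{\mathsf T}\succeq\frac1{2m}I$.*
3. *(No alignment.) For every orthogonal matrix $R$,*
$$\frac1N\sum_i\max_l|\langle Rx_i,u_l\rangle|\le14m^{-3/8},\qquad\frac1N\sum_l\max_i|\langle Ru_l,x_i\rangle|\le14m^{-3/8}.$$

Fix such vectors and an integer $L$ with $2\le L\le\frac18\log_2m$. For $j\in[L]$, put

$$\delta:=\frac{\sqrt m}{30},\qquad a_j:=4^jm^{1/8},\qquad b_j:=\frac{\delta}{a_j}.$$

Then $a_j,b_j\le m^{3/8}$. Let $Y_j$ be the space on $\mathbb R^m$ whose unit ball is the convex hull of the points $\pm b_jx_i$ and the set

$$\big\{y:\ |y|\le1,\ \ a_j|\langle y,u_l\rangle|\le1\text{ for all }l\big\}.$$

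This definition gives, for all $y\in\mathbb R^m$,

$$\|x_i\|_{Y_j}\le\frac1{b_j},\qquad\|y\|_{Y_j}\le|y|+a_j\max_l|\langle y,u_l\rangle|,\tag{11}$$

$$\|u_l\|_{Y_j^*}\le\frac1{a_j},\qquad\|y\|_{Y_j^*}\le|y|+b_j\max_i|\langle y,x_i\rangle|.\tag{12}$$

For the first inequality in (12), we used item 1 of Lemma 5 in the form $b_j|\langle x_i,u_l\rangle|\le b_j/\delta=1/a_j$.

**Lemma 6.** *For all $j,k\in[L]$ and every $m\times m$ matrix $A$,*

$$\|A\|_{S_1}\le\frac{30m\,\|A\|_{Y_j\to Y_k^*}}{\max(b_j,b_k)},\qquad\|A\|_{S_1}\le\frac{30m\,\|A\|_{Y_k^*\to Y_j}}{\max(a_j,a_k)}.$$

*Proof.* Write $A=RW$ with $R$ orthogonal and $W$ positive semidefinite, so that $\operatorname{tr}W=\|A\|_{S_1}$. Then

$$\frac{\|A\|_{S_1}}{2m}\overset{(a)}{\le}\frac1N\sum_i\langle Ax_i,Rx_i\rangle\overset{(b)}{\le}\frac{\|A\|_{Y_j\to Y_k^*}}{b_j}\cdot\frac1N\sum_i\|Rx_i\|_{Y_k}\overset{(c)}{\le}\frac{15\,\|A\|_{Y_j\to Y_k^*}}{b_j}.$$

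Here (a) follows from $\langle Ax_i,Rx_i\rangle=\langle Wx_i,x_i\rangle$ and item 2 of Lemma 5. Step (b) uses (1) and (11). Step (c) uses (11), item 3 of Lemma 5, and $a_k\le m^{3/8}$.

Applying the same estimate to $A^{\mathsf T}$ and using (1), we may replace $b_j$ by $b_k$. This proves the first inequality. The second is proved in the same way, with the vectors $u_l$ and (12) in place of the vectors $x_i$ and (11). ∎

**Lemma 7.** *Let $Y_0$ be a normed space with $0\le\dim Y_0<m$, and let $X$ be the $\ell_1$-sum of $Y_0,Y_1,\dots,Y_L$. Then*

$$d_{\rm BM}(X,X^*)\ge10^{-6}L\sqrt m.$$

*Proof.* The space $X^*$ is the $\ell_\infty$-sum of the spaces $Y_j^*$. Let $T:X\to X^*$ be invertible and let $S:=T^{-1}$. Denote their blocks by $T_{kj}:Y_j\to Y_k^*$ and $S_{jk}:Y_k^*\to Y_j$. In this proof, a norm without a subscript is the operator norm between the indicated spaces.

We have $\|T_{kj}\|\le\|T\|$. For $S$, a stronger bound holds: for every integer $s$,

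$$\sum_{j:\ j,\,j+s\in[L]}\|S_{j,j+s}\|\le\|S\|.\tag{13}$$

To see this, choose unit vectors $v_j\in Y_{j+s}^*$ and $v_j'\in Y_j^*$ with $\langle S_{j,j+s}v_j,v_j'\rangle=\|S_{j,j+s}\|$. For independent uniform signs $\varepsilon_j$, the vectors $v:=\sum_j\varepsilon_jv_j$ and $v':=\sum_j\varepsilon_jv_j'$ lie in the unit ball of $X^*$. The left side of (13) equals $\mathbb E\langle Sv,v'\rangle$, which is at most $\|S\|$.

Define $Lm\times Lm$ matrices $\tilde T$ and $\tilde S$ through their blocks

$$\tilde T_{kj}:=\sqrt{b_kb_j}\;T_{kj},\qquad\tilde S_{jk}:=\frac{S_{jk}}{\sqrt{b_jb_k}}\qquad(j,k\in[L]).$$

By the choice of $a_j$ and $b_j$,

$$\frac{\sqrt{b_jb_k}}{\max(b_j,b_k)}=2^{-|j-k|},\qquad\frac{1}{\sqrt{b_jb_k}\,\max(a_j,a_k)}=\frac{2^{-|j-k|}}{\delta}.$$

We apply Lemma 6 to each block and add the results. Using (13) and $\sum_{s\in\mathbb Z}2^{-|s|}=3$, we obtain

$$\|\tilde T\|_{S_1}\le90\,mL\,\|T\|,\qquad\|\tilde S\|_{S_1}\le\frac{90\,m}{\delta}\,\|S\|.\tag{14}$$

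Since $ST=I$, the $(j,k)$ block of $I-\tilde S\tilde T$ is $\sqrt{b_k/b_j}\;S_{j0}T_{0k}$. So $I-\tilde S\tilde T$ factors through $Y_0^*$, and its kernel $V$ has dimension $r\ge(L-1)m$.

The restriction of $\tilde T$ to $V$ is injective. Its singular value decomposition gives orthonormal vectors $w_1,\dots,w_r\in V$, orthonormal vectors $w_1',\dots,w_r'$, and numbers $\sigma_i>0$ with $\tilde Tw_i=\sigma_iw_i'$. As $\tilde S\tilde Tw_i=w_i$, we have $\tilde Sw_i'=\sigma_i^{-1}w_i$. Therefore

$$\|\tilde T\|_{S_1}\|\tilde S\|_{S_1}\ge\Big(\sum_i\sigma_i\Big)\Big(\sum_i\sigma_i^{-1}\Big)\ge r^2\ge\frac{L^2m^2}{4}.$$

Comparing this with (14) gives $\|T\|\|S\|\ge\delta L/32400\ge10^{-6}L\sqrt m$. ∎

**Corollary 1.** *$\Delta_n\ge c\sqrt{n\log n}$ for every $n\ge2$.*

*Proof.* Since $\Delta_n\ge1$, it suffices to consider large $n$. Let $m$ be the power of two with

$$\frac{16n}{\log_2n}\le m<\frac{32n}{\log_2n},$$

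and let $L:=\lfloor n/m\rfloor$. Then $L\ge\frac1{32}\log_2n-1\ge2$. Since $m\ge\sqrt n$, we also have $L\le\frac1{16}\log_2n\le\frac18\log_2m$. Lemma 7 with $Y_0:=\ell_2^{n-Lm}$ gives an $n$-dimensional space whose distance to its dual is at least $10^{-6}L\sqrt m\ge c\sqrt{n\log n}$. ∎

## VI. Concluding Remarks

Theorem 1 shows that $\Delta_n=n^{1/2+o(1)}$ and that $\Delta_n/\sqrt n\to\infty$. It does not determine the power of the logarithm: the two bounds in (2) differ by a factor of order $(\log n)^{3/2}$.

The two logarithms in the upper bound have different sources. One is the $K$-convexity constant, and it disappears for any class of spaces on which $\kappa$ is bounded. The other is the number of cells in Lemma 3. Section V shows that a space with $L$ separated levels can lose a factor of order $\sqrt L$ relative to $\sqrt n$. We do not know whether a loss of order $L$ can occur, or whether the two sources of loss can be combined in one space.

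## Appendix

### A. Table of Symbols

| Symbol | Meaning |
|---|---|
| $d_{\rm BM}(X,Y)$ | Banach–Mazur distance |
| $d_X$ | Distance from $X$ to Euclidean space |
| $\Delta_n$ | Largest distance from an $n$-dimensional space to its dual |
| $\ell_X(A)$ | Root mean square of the norm of $Ag$ in $X$ |
| $\kappa(X)$ | $K$-convexity constant |
| $E_j,\ P_j,\ n_j,\ t_j$ | Block, its projection, its dimension and its level |
| $D_-,\ D_+$ | Matrices associated with a block structure |
| $\mathcal M$ | Symmetric matrices with spectrum in $[1,\Lambda]$ |
| $J$ | Number of dyadic cells covering $[1,\Lambda]$ |
| $B_M$ | Weight matrix from Lemma 3 |
| $Y_j,\ a_j,\ b_j$ | Summands used in the converse, and their parameters |

### B. Proof of Lemma 2

Let $G_j$ be independent maps of $E_j$ whose matrices in orthonormal bases have independent standard Gaussian entries. Consider the polar decomposition $G_j=U_jA_j$, where $A_j:=(G_j^{\mathsf T}G_j)^{1/2}$. By rotation invariance, $U_j$ is Haar distributed and independent of $A_j$, and $\mathbb EA_j=\gamma_jI$ for a scalar $\gamma_j$.

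We have $\mathbb E\operatorname{tr}A_j^2=n_j^2$ and $\mathbb E\operatorname{tr}A_j^4=n_j^2(2n_j+1)\le3n_j^3$. Hölder's inequality gives

$$n_j^2\le(n_j\gamma_j)^{2/3}(3n_j^3)^{1/3},$$

that is, $\gamma_j^2\ge n_j/3$.

The map $\bigoplus_jc_jU_j$ is the conditional expectation of $\bigoplus_j(c_j/\gamma_j)G_j$ given all the $U_j$. By Jensen's inequality,

$$\mathbb E\Big\|\bigoplus_jc_jU_j\Big\|_{Y^*\to Y}\le\mathbb E\max_{u,v}Z_{u,v},\qquad Z_{u,v}:=\sum_j\frac{c_j}{\gamma_j}\langle G_ju_j,v_j\rangle.$$

Here $u,v$ range over the unit ball of $Y^*$, and $u_j:=P_ju$, $v_j:=P_jv$. Every vector in this ball has Euclidean norm at most $a$. Hence

$$\|v_ju_j^{\mathsf T}-v_j'u_j'^{\mathsf T}\|_{\rm HS}\le a|u_j-u_j'|+a|v_j-v_j'|.$$

With $D:=\sum_jc_jn_j^{-1/2}P_j$, it follows that

$$\mathbb E(Z_{u,v}-Z_{u',v'})^2=\sum_j\frac{c_j^2}{\gamma_j^2}\|v_ju_j^{\mathsf T}-v_j'u_j'^{\mathsf T}\|_{\rm HS}^2\le6a^2\big(|D(u-u')|^2+|D(v-v')|^2\big).$$

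The right side is the variance of the corresponding increment of

$$Z'_{u,v}:=\sqrt6\,a\big(\langle Dg,u\rangle+\langle Dg',v\rangle\big),$$

where $g'$ is an independent copy of $g$. The Sudakov–Fernique inequality [22, Theorem 7.2.11] states that, of two centered Gaussian processes, the one with smaller increment variances has the smaller expected supremum. Thus

$$\mathbb E\max_{u,v}Z_{u,v}\le\mathbb E\max_{u,v}Z'_{u,v}=2\sqrt6\,a\;\mathbb E\|Dg\|_Y\le5a\,\ell_Y(D).\qquad∎$$

### C. Proof of Lemma 5

We sample from a dual BCH code, a standard source of signs with limited independence [23]. Fully independent signs would lose a factor $\sqrt{\log m}$ in item 1, which would cancel the gain in Corollary 1.

Let $\mathbb F$ be the field with $m\ge32$ elements, and let $\operatorname{Tr}:\mathbb F\to\mathbb F_2$ be the trace. For a polynomial $f\in\mathbb F[z]$, define the unit vector

$$w_f:=m^{-1/2}\big((-1)^{\operatorname{Tr}f(z)}\big)_{z\in\mathbb F}\in\mathbb R^m.$$

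Let $w:=w_f$, with $f$ uniform among the polynomials of degree less than $32$. We take the $x_i$ and $u_l$ to be $2N$ independent copies of $w$. It suffices to show that each item holds with probability tending to $1$ as $m\to\infty$.

By polynomial interpolation, any $32$ coordinates of $\sqrt m\,w$ are independent uniform signs. So the moments of $w$ up to order $32$ are those of a vector of independent signs divided by $\sqrt m$. With Khintchine's inequality, this gives

$$\mathbb E\,ww^{\mathsf T}=\frac1mI,\qquad\big(\mathbb E\langle w,v\rangle^{32}\big)^{1/32}\le\sqrt{\frac{32}{m}}\;|v|\quad(v\in\mathbb R^m).\tag{15}$$

*Item 1.* We use Weil's bound [24, Theorem 5.38]: if $f\in\mathbb F[z]$ has odd degree $e$, then

$$\Big|\sum_{z\in\mathbb F}(-1)^{\operatorname{Tr}f(z)}\Big|\le(e-1)\sqrt m.$$

For fixed $i,l$, we have $\langle x_i,u_l\rangle=m^{-1}\sum_z(-1)^{\operatorname{Tr}f(z)}$ with $f$ uniform of degree less than $32$. The identity $\operatorname{Tr}(\alpha z^{2e})=\operatorname{Tr}(\sqrt\alpha\,z^e)$ allows us to move every nonconstant monomial of even degree to an odd degree without changing $\operatorname{Tr}f$.

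Conditionally on the original even coefficients, the resulting $16$ odd coefficients are independent and uniform. They all vanish with probability $m^{-16}$. Otherwise, Weil's bound gives $|\langle x_i,u_l\rangle|\le30/\sqrt m$. There are $N^2=m^8$ pairs, so item 1 fails with probability at most $m^{-8}$.

*Item 2.* By (15) and independence,

$$\mathbb E\Big\|\frac mN\sum_ix_ix_i^{\mathsf T}-I\Big\|_{\rm HS}^2\le\frac{m^2}{N}=m^{-2}.$$

By Markov's inequality, this norm exceeds $1/2$ with probability at most $4m^{-2}$. The same holds for the $u_l$.

*Item 3.* Condition on the $u_l$, and consider the seminorm

$$q(R):=\frac1N\sum_i\max_l|\langle Rx_i,u_l\rangle|$$

on $m\times m$ matrices. For a fixed $R$ with $\|R\|_{\rm op}\le1$, the summands are independent and lie in $[0,1]$. By (15), their mean is at most

$$\Big(\sum_l\mathbb E\langle w,R^{\mathsf T}u_l\rangle^{32}\Big)^{1/32}\le N^{1/32}\sqrt{\frac{32}{m}}\le6m^{-3/8}.$$

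Hoeffding's inequality shows that $q(R)>7m^{-3/8}$ has probability at most $\exp(-2Nm^{-3/4})=\exp(-2m^{13/4})$.

The unit ball of $\|\cdot\|_{\rm op}$ contains a $\frac12$-net with at most $5^{m^2}$ elements. So with probability tending to $1$, we have $q\le7m^{-3/8}$ on this net. In that case, the maximum $q^*$ of $q$ on the unit ball satisfies $q^*\le7m^{-3/8}+q^*/2$. Hence $q^*\le14m^{-3/8}$. The second inequality in item 3 follows by exchanging the two families. ∎

## References

[1] F. John. Extremum problems with inequalities as subsidiary conditions. In *Studies and Essays Presented to R. Courant on his 60th Birthday*, pages 187–204. Interscience, 1948.

[2] E. D. Gluskin. The diameter of the Minkowski compactum is roughly equal to $n$. *Funktsional. Anal. i Prilozhen.*, 15(1):72–73, 1981.

[3] J. Bourgain and V. D. Milman. Distances between normed spaces, their subspaces and quotient spaces. *Integral Equations and Operator Theory*, 9:31–46, 1986.

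[4] M. Frey, I. Bjelaković, M. C. Gastpar, and J. Zhu. Simultaneous computation and communication over MAC. arXiv preprint, January 2024.

[5] N. Tomczak-Jaegermann. *Banach–Mazur Distances and Finite-Dimensional Operator Ideals*. Longman, 1989.

[6] M. Lassak and S. J. Szarek. Banach–Mazur distance and related methods of comparing convex bodies. arXiv:2611.21947, 2026.

[7] A. A. Giannopoulos. A note on the Banach–Mazur distance to the cube. In *Geometric Aspects of Functional Analysis*, Operator Theory: Advances and Applications 77, pages 67–73. Birkhäuser, 1995.

[8] O. Friedland, A. Naor, and P. Youssef. On the Banach–Mazur radius of $\ell_\infty^n$. arXiv:2608.21112, 2026.

[9] K. Tikhomirov. On the Banach–Mazur distance to cross-polytope. *Advances in Mathematics*, 345:598–617, 2019.

[10] O. Friedland. Variational sparsification, functional Helly theorems, and distance to the cube. arXiv:2610.36917, 2026.

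[11] N. Tomczak-Jaegermann. The Banach–Mazur distance between the trace classes $c_p^n$. *Proceedings of the American Mathematical Society*, 72:305–308, 1978.

[12] Y. Benyamini and Y. Gordon. Random factorization of operators between Banach spaces. *Journal d'Analyse Mathématique*, 39:45–74, 1981.

[13] W. J. Davis, V. D. Milman, and N. Tomczak-Jaegermann. The distance between certain $n$-dimensional Banach spaces. *Israel Journal of Mathematics*, 39:1–15, 1981.

[14] S. Chevet. Séries de variables aléatoires gaussiennes à valeurs dans $E\hat\otimes_\varepsilon F$. *Séminaire sur la Géométrie des Espaces de Banach 1977–1978*, Exposé 19. École Polytechnique, 1978.

[15] M. B. Marcus and G. Pisier. *Random Fourier Series with Applications to Harmonic Analysis*. Princeton University Press, 1981.

[16] D. R. Lewis. Ellipsoids defined by Banach ideal norms. *Mathematika*, 26:18–29, 1979.

[17] T. Figiel and N. Tomczak-Jaegermann. Projections onto Hilbertian subspaces of Banach spaces. *Israel Journal of Mathematics*, 33:155–171, 1979.

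[18] G. Pisier. *The Volume of Convex Bodies and Banach Space Geometry*. Cambridge University Press, 1989.

[19] A. M. Olevskii. *Fourier Series with Respect to General Orthogonal Systems*. Springer, 1975.

[20] J. Bourgain. On uniformly bounded bases in spaces of holomorphic functions. *American Journal of Mathematics*, 138(2):571–584, 2016.

[21] H. H. Bauschke and P. L. Combettes. *Convex Analysis and Monotone Operator Theory in Hilbert Spaces*. Springer, 2011.

[22] R. Vershynin. *High-Dimensional Probability: An Introduction with Applications in Data Science*. Cambridge University Press, 2018.

[23] N. Alon, L. Babai, and A. Itai. A fast and simple randomized parallel algorithm for the maximal independent set problem. *Journal of Algorithms*, 7:567–583, 1986.

[24] R. Lidl and H. Niederreiter. *Finite Fields*. Cambridge University Press, 2nd edition, 1997.
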